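\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\UF}{\mathsf{UF}}
\newcommand{\UFc}{\mathsf{UF}^{\mathsf c}}
\newcommand{\Sph}{\mathsf{Sphere}}
\newcommand{\Fam}{\mathsf{Fam}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bS}{\mathbb S}

\title{Gluing, Dialectica, and the independence\\ of higher inductive types}
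\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that higher inductive types cannot be eliminated from univalent foundations, even classically. A gluing construction gives a model of Martin-L\"of type theory with a hierarchy of univalent universes, propositional resizing, excluded middle and choice, in which no universe contains an $n$-sphere for any $n\geq 2$. Hence finite colimits, which are redundant in the definition of an elementary topos, are not redundant in that of an elementary $\infty$-topos. A second model, a stable form of the Diller-Nahm construction, satisfies the same axioms and has all pushouts, but refutes the existence of a simple recursive higher inductive type.
\end{abstract}

\section{Introduction}

G\"odel's Dialectica interpretation \cite{Godel} describes a proposition by a type $U$ of witnesses and, for each $u:U$, a type $X_u$ of counterexamples. In the variant of Diller and Nahm \cite{DN}, a map from $(U,X)$ to $(V,Y)$ consists of functions
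\begin{equation}\label{eq:dn}
  f:U\to V,\qquad F_u:Y_{f(u)}\to (X_u)^\bullet\quad(u:U),
\end{equation}
where $(-)^\bullet$ forms finite multisets. Building on de Paiva's Dialectica categories \cite{dePaiva}, Moss and von Glehn \cite{MvG} turned both interpretations into models of intensional Martin-L\"of type theory. Their method is to glue a fibration of new types onto a base model and to determine which type constructors exist in the result. They proposed it as the start of a model theory for dependent types.

A basic task for such a model theory is to decide which type constructors can be defined from the others. For higher inductive types there is a long record of positive answers. Mikkelsen and Par\'e showed that the finite colimits of an elementary topos can be built from its limits and power objects \cite{Pare}. In Voevodsky's univalent foundations, resizing gives propositional truncations and set quotients, and univalence then gives the circle \cite{BBGS}. Frey and Rasekh \cite{FR} constructed finite coproducts in any locally cartesian closed $\infty$-category with a subobject classifier. This left open whether one can construct the $2$-sphere, and whether pushouts follow from the other axioms for an elementary $\infty$-topos \cite{ShElem,Rasekh}. We answer both questions in the negative.

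\begin{theorem*}[\ref{thm:spheres}, \ref{cor:pare}]
Martin-L\"of type theory with a hierarchy of univalent universes, propositional resizing, excluded middle and choice has a model in which no universe contains an $n$-sphere for any $n\geq2$. There is an $\infty$-category satisfying all the axioms of an elementary $\infty$-topos except the existence of pushouts.
\end{theorem*}

Here a sphere is only required to eliminate into its own universe, and only with propositional computation rules. Once pushouts are assumed, many recursive higher inductive types can be built from them, for example the truncations \cite{Rijke}. With choice one might expect to build all of them by transfinite iteration. Our second model shows that this too is impossible.

\begin{theorem*}[\ref{thm:dill}, \ref{thm:hit}]
The Diller-Nahm construction, with chain complexes in place of multisets, gives a model of the same theory with all pushouts. In this model a higher inductive type with two point constructors and one path constructor does not exist.
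\end{theorem*}

Both models are fibred over the $\infty$-category of spaces. In the models of \cite{MvG} the identity types take no account of the fibres. In ours they do, which makes univalence possible, but the fibres are invisible to every truncated type. This is why the classical axioms are inherited from the base. As in \cite{MvG}, the projection to the base does not preserve $\Pi$-types.

We fix the type theory in \S\ref{sec:hits}, and in \S\ref{sec:display} we reduce the construction of models to that of suitable classes of maps in an $\infty$-topos. The gluing construction is in \S\ref{sec:gluing}. Its input, given in \S\ref{sec:spheres}, is an $\infty$-topos in which the spheres differ from their hypercompletions. In \S\ref{sec:bounded} we glue on many copies of this difference and let each type use only boundedly many of them, whereas a sphere would have to use them all. The Diller-Nahm model is prepared in \S\ref{sec:stable} and built in \S\ref{sec:dill}. We work in ZFC with a proper class of inaccessible cardinals.

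\subsection*{Related work}

Anel \cite{Anel} showed that the $\pi$-finite spaces are locally cartesian closed and have a subobject classifier but lack pushouts. That example has no natural numbers, and no universe which contains the booleans and is closed under $\Sigma$-types. If a whole universe of types is impredicative, rather than just the propositions, then higher inductive types can be encoded \cite{AFS,ShImp}. Lumsdaine and Shulman \cite{LS}, following Blass \cite{Blass}, gave a higher inductive type that cannot be built from pushouts. Their example is a set, and the argument depends on a failure of choice.

Polynomial models always refute function extensionality \cite{vG}. Cavallo and H\"ofer \cite{CH} showed that they can satisfy a weakened, categorical form of univalence. The fact that families of objects of a presentable stable $\infty$-category form an $\infty$-topos is due to Biedermann and Joyal; see \cite{Hoyois}. Dialectica formulas for exponentials in categories of families with biproducts appear in \cite{LNV} as well as in \cite{MvG}. The counting argument in \S\ref{sec:dill} is in the spirit of Reynolds \cite{Reynolds}.

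We rely on Shulman's strict universes \cite{ShUniv} and on the theory of left exact modalities \cite{RSS,ABFJ}. The spaces in \S\ref{sec:spheres} are those of Kahn \cite{Kahn} and Taylor \cite{Taylor}. That section restates their examples for sheaves, and its conclusion may well be known to experts.

\section{Higher inductive types}\label{sec:hits}

Let $\UF$ be intensional Martin-L\"of type theory with $\Sigma$-, $\Pi$-, identity, unit, empty, binary sum and natural number types, function extensionality, and univalent universes $\cU_0,\cU_1,\dots$ closed under these constructors. As in \cite{ShUniv}, the universes are \`a la Tarski, $\cU_{i+1}$ has a code for $\cU_i$, and types are lifted explicitly. We include the resizing axiom, which says that lifting is an equivalence on propositions. Let $\UFc$ be $\UF$ with excluded middle and the axiom of choice \cite[\S3.4, \S3.8]{HoTT} in every universe.

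\subsection*{Spheres and pushouts}

\begin{definition}
The type $\Sph^n_i$ consists of the triples $S:\cU_i$, $s:S$, $\ell:\Omega^n(S,s)$ such that, for every $A:\cU_i$, evaluation at $(s,\ell)$ is an equivalence
\[
  (S\to A)\longrightarrow \textstyle\sum_{a:A}\Omega^n(A,a).
\]
\end{definition}

Any type in $\cU_i$ with the induction principle of the $n$-sphere for families in $\cU_i$ gives an element of $\Sph^n_i$. The \emph{pushout axioms} assign to every span in $\cU_i$ a cocone with vertex in $\cU_i$, and say for each $j$ that it is universal among cocones with vertex in $\cU_j$.

\subsection*{A recursive example}

For a pointed type $(A,a_0)$, consider the higher inductive type $H$ with constructors
\begin{equation}\label{eq:hit}
  b:H,\qquad c:(A\to H)\to A\to H,\qquad e:\textstyle\prod_{f:A\to H}\ c(f,a_0)=b .
\end{equation}
Assume the pushout axioms, and let $\Phi_A(H)$ be the pushout of
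\[
  1\longleftarrow H^A\xrightarrow{\ (\mathrm{id},a_0)\ } H^A\times A .
\]
Then the data \eqref{eq:hit} amount to an algebra structure $\sigma:\Phi_A(H)\to H$. In a Grothendieck $\infty$-topos $\Phi_A$ is accessible, so it has an initial algebra. We need the usual argument of Lambek.

\begin{lemma}\label{lem:lambek}
If $A$ and $H$ lie in $\cU_i$ and $(H,\sigma)$ is homotopy-initial among algebras in $\cU_i$, then $\sigma$ is an equivalence.
\end{lemma}
\begin{proof}
Let $h$ be the algebra map to $(\Phi_AH,\Phi_A\sigma)$. Then $\sigma h$ underlies an algebra endomorphism of $H$, so $\sigma h=\mathrm{id}$. Hence $h\sigma=\Phi_A(\sigma)\Phi_A(h)=\Phi_A(\sigma h)=\mathrm{id}$.
\end{proof}

\section{Display maps in $\infty$-toposes}\label{sec:display}

Unless we say `elementary', an $\infty$-topos is one in the sense of \cite{HTT}. We write $\cS$ for the $\infty$-topos of spaces and $\Delta\dashv\Gamma$ for constant objects and global sections. A \emph{surjection} is an effective epimorphism.

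A class $\cD$ of maps in an $\infty$-topos is \emph{local} if it is stable under pullback, is closed under coproducts, and contains every map whose pullback along some surjection lies in $\cD$. Suppose that $\cD$ is local and that the space of $\cD$-maps with codomain $X$ is essentially small for every $X$. Then this space is naturally $\Map(X,U)$ for an object $U$, the \emph{classifier} of $\cD$ \cite[6.1.6.3, 6.2.3.14]{HTT}.

\begin{definition}
A \emph{display class} is a local class $\cD$ with a classifier such that
\begin{itemize}
\item[(i)] $\cD$ contains all monomorphisms and the map $\Delta\mathbb N\to1$;
\item[(ii)] $\cD$ is closed under composition and under forming diagonals $Y\to Y\times_XY$;
\item[(iii)] if $q:Z\to Y$ and $p:Y\to X$ lie in $\cD$, then so does $\Pi_pZ\to X$.
\end{itemize}
A \emph{tower} is a sequence of display classes $\cD_0\subseteq\cD_1\subseteq\cdots$ whose classifiers $U_i$ satisfy $(U_i\to1)\in\cD_{i+1}$.
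\end{definition}

It follows from (ii) that $f\in\cD$ whenever $g,gf\in\cD$, and that $\cD$ is closed under pullbacks formed in the arrow category.

\subsection*{Universes}

\begin{theorem}[{\cite[Theorem 11.2]{ShUniv}}]\label{thm:shulman}
Every $\infty$-topos is presented by a model category, with all objects cofibrant, which interprets the type constructors of $\UF$ and $W$-types by the corresponding $\infty$-categorical constructions. Any increasing sequence of sufficiently large inaccessible cardinals gives a hierarchy of strict univalent universes closed under the constructors of $\UF$. The universe for $\kappa$ classifies the relatively $\kappa$-compact maps.
\end{theorem}

We call relatively $\kappa$-compact maps \emph{$\kappa$-small}. In $\cS$ they are the maps with $\kappa$-small fibres.

\begin{lemma}\label{lem:small}
Let $G:\cE\to\cE'$ be an accessible left exact functor between $\infty$-toposes. For all sufficiently large inaccessible $\kappa$, the $\kappa$-small maps form display classes in $\cE$ and $\cE'$, and $G$ preserves them.
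\end{lemma}
\begin{proof}
The first claim follows from Theorem \ref{thm:shulman}, since every monomorphism is a pullback of the universal one. For large inaccessible $\kappa$, both $\infty$-toposes are $\kappa$-accessible, their $\kappa$-compact objects are closed under finite limits, and $G$ preserves $\kappa$-filtered colimits and $\kappa$-compact objects \cite[\S5.4.2, \S6.1.6]{HTT}. Let $Y\to X$ be $\kappa$-small. A map $C\to GX$ from a $\kappa$-compact object factors through $GX'$ for some $X'\to X$ with $X'$ $\kappa$-compact. Then $C\times_{GX}GY\simeq C\times_{GX'}G(X'\times_XY)$ is $\kappa$-compact.
\end{proof}

\begin{proposition}\label{prop:tower}
A tower in an $\infty$-topos gives a model of $\UF$ in which $\cU_i$ classifies $\cD_i$ and the other constructors have their usual meaning. Each $\cD_i$ is also closed under $W$-types.
\end{proposition}
\begin{proof}
Take strict universes $\cV_0,\cV_1,\dots$ so large that $\cV_0$ classifies every map in every $\cD_i$. The induced map $U_i\to\cV_i$ is a monomorphism. Represent it by a fibration, that is, by a family of propositions $P_i$. Put $\cU_i=\sum_{A:\cV_i}P_i(A)$, decoded through the first projection. As a subtype of a univalent universe, $\cU_i$ is univalent.

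Consider a rule that forms a code in $\cU_i$, in the generic context for its premises. The corresponding rule for $\cV_i$ supplies the first component, with the required equation for decoding. The type so coded lies in $\cD_i$ by the definition of a tower. (For a binary sum over $X$, factor through $X\times2$ and use locality.) Hence $P_i$ has a section at this code up to homotopy, and a strict one because the context is cofibrant. We choose this section once and define all instances of the rule by substitution. Resizing holds because every monomorphism lies in $\cD_0$.

Finally, $M$-types can be built from $\Sigma$, $\Pi$, identity types and $\mathbb N$ \cite{ACS}. The canonical map from a $W$-type to the corresponding $M$-type is an equivalence on identity types, by $W$-induction. So it is a monomorphism and lies in $\cD_i$.
\end{proof}

The \emph{union} of a tower is the full subcategory of objects $X$ such that $X\to1$ lies in some $\cD_i$. It is closed under finite limits, finite coproducts, subobjects and dependent products. It contains $\Delta\mathbb N$ and the $U_i$, and each of its maps is classified by some $U_i$. It also contains the subobject classifier, which is a subobject of $U_0$. Thus it satisfies all the axioms of an elementary $\infty$-topos \cite{ShElem,Rasekh} that do not concern pushouts.

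\section{The gluing construction}\label{sec:gluing}

\subsection*{Cartesian maps}

Let $r:\cE\to\cE'$ be a left exact functor between $\infty$-toposes with a fully faithful right adjoint $\iota$. A map $Y\to X$ is \emph{$r$-cartesian} if the comparison $Y\to X\times_{\iota rX}\iota rY$ is an equivalence. The following is standard \cite{RSS,ABFJ}.

\begin{lemma}\label{lem:cart}\leavevmode
\begin{itemize}
\item[(i)] The $r$-cartesian maps form a local class, closed under composition and diagonals. They are right orthogonal to the maps inverted by $r$.
\item[(ii)] The functor $r$ is an equivalence from the $r$-cartesian maps over $X$ to $\cE'/rX$.
\item[(iii)] If $q:Z\to Y$ and $p:Y\to X$ are $r$-cartesian, then so is $\Pi_pZ\to X$, and $r(\Pi_pZ)\simeq\Pi_{rp}rZ$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $\iota r$ is left exact, the comparison maps are stable under base change, which gives locality. The rest of (i) follows from left exactness and adjointness. The inverse in (ii) applies $\iota$ and pulls back along $X\to\iota rX$. For (iii), $\iota$ preserves dependent products because $r$ preserves pullbacks, and dependent products commute with base change along $X\to\iota rX$.
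\end{proof}

\begin{definition}
A \emph{thickening} is such a functor $r:\cE\to\cS$ for which every $n$-truncated map is $r$-cartesian, for all $n$. We call $rX$ the \emph{base} of $X$.
\end{definition}

\begin{lemma}\label{lem:thick}
In a thickening, an object is initial if and only if its base is empty, and a map is a surjection if and only if its base is. Every tower in a thickening gives a model of $\UFc$.
\end{lemma}
\begin{proof}
Monomorphisms are cartesian, so by Lemma \ref{lem:cart}(ii) the subobjects of $X$ correspond to the subsets of $\pi_0(rX)$. This gives the first claim and excluded middle. It also gives the second claim, since $r$ preserves images. For choice, let $p:Y\to X$ and $q:Z\to Y$ be $0$-truncated, with $q$ a surjection. By Lemma \ref{lem:cart}(iii), the base of $\Pi_pZ\to X$ is $\Pi_{rp}rZ\to rX$. This is a surjection by choice in $\cS$.
\end{proof}

In particular, $X$ is the coproduct of the subobjects that correspond to the single elements of $\pi_0(rX)$. We call these the \emph{components} of $X$.

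\subsection*{The glued $\infty$-topos}

Fix an $\infty$-topos $\cB$. Let $L:\cB\to\cB$ be hypercompletion, the accessible left exact localization which inverts exactly the $\infty$-connected maps \cite[\S6.5.2]{HTT}. Write $\widehat\cB$ for its image, and put $F=L\Delta:\cS\to\cB$.

\begin{definition}
For a set $I$, let $\mathsf{Gl}_I$ be the comma $\infty$-category whose objects $X$ consist of a space $|X|$ and maps $X_\alpha\to F|X|$ in $\cB$, one for each $\alpha\in I$. We call $X_\alpha$ a \emph{coordinate} of $X$. Let $\cE_I\subseteq\mathsf{Gl}_I$ be the full subcategory of objects for which all the maps $X_\alpha\to F|X|$ are $\infty$-connected.
\end{definition}

The condition says that $LX_\alpha\simeq F|X|$. So $\cE_I$ is the pullback $\cS\times_{\widehat\cB^I}\cB^I$ of left exact, colimit-preserving functors. It is therefore an $\infty$-topos, with finite limits and colimits computed separately on the base and on each coordinate \cite[6.3.2.3]{HTT}.

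For $J\subseteq I$, forgetting coordinates gives $r_J:\cE_I\to\cE_J$. It has a fully faithful right adjoint $\iota_J$, which puts $X_\alpha=F|X|$ for $\alpha\notin J$. We call a map \emph{$J$-supported} if it is $r_J$-cartesian. Equivalently, its coordinates outside $J$ are $L$-cartesian. In particular, $X\to1$ is $J$-supported just when $X_\alpha$ is hypercomplete for all $\alpha\notin J$.

\begin{lemma}\label{lem:glthick}
The functor $r_\emptyset:\cE_I\to\cS$ is a thickening.
\end{lemma}
\begin{proof}
If $Y\to X$ is $n$-truncated, so is each coordinate. The comparison $Y_\alpha\to X_\alpha\times_{LX_\alpha}LY_\alpha$ is then both $n$-truncated and $\infty$-connected, so it is an equivalence.
\end{proof}

\subsection*{$\Pi$-types}

Call an inaccessible $\kappa$ \emph{adequate} if Lemma \ref{lem:small} holds at $\kappa$ for $\Delta$, $L$ and $\Gamma$. A map in $\mathsf{Gl}_I$ is \emph{$\kappa$-small} if its base and all its coordinates are. The base of a dependent product in $\cE_I$ receives a contribution from every coordinate, as with the quasifibred $\Pi$-types of \cite{MvG}. To control its size we must therefore bound the number of coordinates.

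\begin{proposition}\label{prop:pi}
Let $\kappa$ be adequate and let $J$ have cardinality less than $\kappa$. If $q:Z\to Y$ and $p:Y\to X$ are $\kappa$-small maps in $\cE_J$, then so is $\Pi_pZ\to X$.
\end{proposition}
\begin{proof}
The dependent product $W$ in $\mathsf{Gl}_J$ is given by the usual formula for a comma category (compare \cite{ShInv}). Its base is $|W|=\Pi_{|p|}|Z|$, and $W_\alpha$ is the pullback of
\[
  \Pi_{p_\alpha}Z_\alpha\longrightarrow\Pi_{p_\alpha}\bigl(Y_\alpha\times_{F|Y|}F|Z|\bigr)\longleftarrow X_\alpha\times_{F|X|}F|W|,
\]
where the second map is induced by applying $F$ to evaluation. All three objects are $\kappa$-small over $X_\alpha$, so $W\to X$ is $\kappa$-small.

We claim that the inclusion $\cE_J\subseteq\mathsf{Gl}_J$ has the right adjoint $R$ given by
\begin{equation}\label{eq:R}
  |RW|=|W|\times_{\prod_\alpha\Gamma F|W|}\textstyle\prod_\alpha\Gamma LW_\alpha,
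  \qquad
  (RW)_\alpha=W_\alpha\times_{LW_\alpha}F|RW| .
\end{equation}
Here $F|RW|\to LW_\alpha$ is the transpose of a projection. The map $(RW)_\alpha\to F|RW|$ is a pullback of $W_\alpha\to LW_\alpha$, so $RW$ lies in $\cE_J$. For $V\in\cE_J$ and hypercomplete $C\in\cB$ we have $\Map(V_\alpha,C)\simeq\Map(|V|,\Gamma C)$. Hence
\[
  \Map(|V|,|RW|)\simeq\Map(|V|,|W|)\times_{\prod_\alpha\Map(V_\alpha,F|W|)}\textstyle\prod_\alpha\Map(V_\alpha,LW_\alpha).
\]
Combining this with the second formula in \eqref{eq:R} gives
\[
  \Map(V,RW)\simeq\Map(|V|,|RW|)\times_{\prod_\alpha\Map(V_\alpha,LW_\alpha)}\textstyle\prod_\alpha\Map(V_\alpha,W_\alpha)\simeq\Map(V,W),
\]
as claimed.

The inclusion preserves pullbacks, so the dependent product in $\cE_J$ is $RW\to RX\simeq X$. The formulas \eqref{eq:R} use only $\Gamma$, $L$, $F$, pullbacks, and products of fewer than $\kappa$ spaces. All of these preserve $\kappa$-small maps.
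\end{proof}

\section{Constant spheres}\label{sec:spheres}

We now find the input $\cB$. We use the following facts about compact Hausdorff spaces and a CW complex $K$.
\begin{itemize}
\item[(a)] There is a natural bijection $\pi_0\Gamma(X,\Delta K)\cong[X,K]$ \cite[7.1.0.1]{HTT}.
\item[(b)] For $f:T\to Q$, the stalk of $f_*\Delta K$ at $q$ is $\Gamma(f^{-1}(q),\Delta K)$ \cite[7.3.1.18]{HTT}. A map of sheaves that is an equivalence on stalks is $\infty$-connected \cite[\S6.5.4]{HTT}.
\item[(c)] For an inverse sequence, $[\lim_kX_k,K]\cong\colim_k[X_k,K]$ \cite[Ch.~I, \S5]{MS}.
\end{itemize}

\begin{lemma}\label{lem:shape}
If $X$ is the limit of a sequence of nonempty finite complexes along null-homotopic maps, then $K\to\Gamma(X,\Delta K)$ is an equivalence for every $K$.
\end{lemma}
\begin{proof}
By (a) and (c) the map is bijective on $\pi_0$ for every $K$. Since $\Gamma\Delta$ is left exact, we may apply this to the iterated loop spaces of $K$ at each base point.
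\end{proof}

In this section $\Sigma$ denotes unreduced suspension.

\begin{lemma}\label{lem:adams}
For each $n\geq2$ there are a finite complex $M$ and maps $v:\Sigma^4M\to M$ and $g:M\to S^n$ such that no composite
\[
  \Sigma^{4k}M\longrightarrow\cdots\xrightarrow{\ \Sigma^4v\ }\Sigma^4M\xrightarrow{\ v\ }M\xrightarrow{\ g\ }S^n
\]
is null-homotopic.
\end{lemma}
\begin{proof}
The mod $3$ Moore spectrum has a self-map $v$ of degree $4$ such that $\alpha_k=jv^ki\in\pi^s_{4k-1}$ has order $3$ for all $k\geq1$, where $i$ includes the bottom cell and $j$ collapses it \cite[Theorem 1.7, \S12]{Adams}. Let $M=S^6\cup_3e^7$. Since $M$ is $5$-connected and $\Sigma^4M$ has dimension $11$, Freudenthal's theorem realizes $v$ as a map $\Sigma^4M\to M$.

The group $\pi_6(S^3)=\mathbb Z/12$ injects into $\pi_3^s=\mathbb Z/24$ \cite{Toda}. So $\alpha_1$ comes from an element of order $3$, which extends to a map $g:M\to S^3$. Stably, $g$ and $jv$ agree on the bottom cell, and hence agree because $\pi^s_4=0$. The displayed composite is therefore stably $jv^{k+1}\neq0$. This proves the case $n=3$, and suspension gives $n>3$. For $n=2$, compose $g$ with the Hopf map. A map into $S^3$ that becomes null in $S^2$ factors up to homotopy through the fibre $S^1\to S^3$, and so was already null.
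\end{proof}

\begin{proposition}\label{prop:taylor}
There is an $\infty$-topos $\cB$ in which $\Delta S^n$ is not hypercomplete for any $n\geq2$.
\end{proposition}
\begin{proof}
Fix $n$ and take $M,v,g$ as above. Following Taylor \cite{Taylor}, let $T=\lim_k\Sigma^{4k}M$ along the maps $\Sigma^{4k}v$, and let $Q=\lim_k\Sigma^{4k}(\ast)$ along the suspensions of $\Sigma^4(\ast)\to\ast$. The maps $f_k=\Sigma^{4k}(M\to\ast)$ induce $f:T\to Q$. By (c), $[Q,S^n]$ has one element, while $[T,S^n]$ has at least two.

A fibre of $f_k$ is a copy of $M$ if all suspension coordinates are interior, and is a point otherwise. When a bonding map carries one such copy of $M$ to another, it is the restriction of $v$ to a slice $M\subseteq\Sigma^4M$. The inclusion of a slice is null-homotopic. So every fibre of $f$ satisfies the hypothesis of Lemma \ref{lem:shape}, and by (b) the unit
\[
  u:\Delta S^n\to f_*\Delta S^n
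\]
is $\infty$-connected in $\Sh(Q)$. By (a), it is not an equivalence on global sections. Hence its domain and codomain are not both hypercomplete. Since $f^*$ preserves $\infty$-connected maps, $f_*$ preserves hypercomplete objects. Thus $\Delta S^n$ fails to be hypercomplete in $\Sh(Q)$ or in $\Sh(T)$.

Let $\cB$ be the $\infty$-topos of sheaves on the disjoint union of the spaces $Q$ and $T$ for all $n\geq2$.
\end{proof}

\section{The bounded-support model}\label{sec:bounded}

Fix $\cB$ as in Proposition \ref{prop:taylor}. We use ordinals as index sets, each being the set of its predecessors. For any fixed $\beta$, the $\beta$-supported objects form an $\infty$-topos, which has spheres of its own. We therefore take a union over $\beta$.

\begin{definition}
Let $\kappa$ be adequate and let $\lambda\geq\kappa$. The class $\cG_\kappa$ in $\cE_\lambda$ consists of the $\kappa$-small maps $Y\to X$ whose restriction to each component of $X$ is $\beta$-supported for some $\beta<\kappa$.
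\end{definition}

\begin{lemma}\label{lem:G}
The class $\cG_\kappa$ is a display class. If $U_\kappa$ is its classifier in $\cE_\kappa$, then its classifier in $\cE_\lambda$ is $\iota_\kappa U_\kappa$.
\end{lemma}
\begin{proof}
The $\kappa$-small maps form a local class, because pullbacks and colimits are computed on the base and on the coordinates. The support condition is stable under pullback and coproducts. If $X'\to X$ is a surjection, then by Lemma \ref{lem:thick} each component of $X$ is covered by a single component of $X'$. So the support condition descends, by Lemma \ref{lem:cart}(i). The $\kappa$-small maps over any object form an essentially small space. Hence $\cG_\kappa$ is local and has a classifier.

Monomorphisms and $\Delta\mathbb N\to1$ are $\kappa$-small, and they are $\emptyset$-supported by Lemma \ref{lem:glthick}. Closure under diagonals follows from Lemma \ref{lem:cart}(i).

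Let $q:Z\to Y$ and $p:Y\to X$ lie in $\cG_\kappa$. To treat $pq$ and $\Pi_pZ$, we may assume that $X$ has one component. Then $Y$ has fewer than $\kappa$ components. As $\kappa$ is regular, $p$ and $q$ are $\beta$-supported for a single $\beta<\kappa$. Hence $pq\in\cG_\kappa$. By Lemma \ref{lem:cart}(iii), $\Pi_pZ\to X$ is $\beta$-supported, and its base and its coordinates below $\beta$ are computed in $\cE_\beta$. They are $\kappa$-small by Proposition \ref{prop:pi}. Each remaining coordinate is a pullback of the image of the base under $F$, so it too is $\kappa$-small.

Finally, every map in $\cG_\kappa$ is $\kappa$-supported. The equivalence of Lemma \ref{lem:cart}(ii) matches the $\cG_\kappa$-maps over $X$ with those over $r_\kappa X$, again because $F$ preserves $\kappa$-small maps. The space of these is $\Map(r_\kappa X,U_\kappa)\simeq\Map(X,\iota_\kappa U_\kappa)$.
\end{proof}

Choose an adequate $\kappa_0$. Given $\kappa_i$, choose an adequate $\kappa_{i+1}>\kappa_i$ such that $U_{\kappa_i}\to1$ and the universal $\cG_{\kappa_i}$-map are $\kappa_{i+1}$-small in $\cE_{\kappa_i}$. Put $\lambda=\sup_i\kappa_i$. In $\cE_\lambda$, the classifier of $\cG_{\kappa_i}$ is then $\kappa_{i+1}$-small and $\kappa_i$-supported. So the classes $\cG_{\kappa_i}$ form a tower. We call the resulting model the \emph{bounded-support model}.

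\begin{theorem}\label{thm:spheres}
The bounded-support model satisfies $\UFc$ and the negation of $\Sph^n_i$ for all $n\geq2$ and all $i$.
\end{theorem}
\begin{proof}
It satisfies $\UFc$ by Lemmas \ref{lem:thick} and \ref{lem:glthick}. Fix $n\geq2$ and $\kappa=\kappa_i$. Let $\bS$ be the constant $n$-sphere of $\cE_\lambda$. Its base is $S^n$, and each of its coordinates is $\Delta S^n\in\cB$.

Suppose that $\Sph^n_i$ is not interpreted by the initial object, and let $X$ be one of its components. Maps from $\bS$ correspond to points equipped with an $n$-fold loop. So we obtain $P\to X$ in $\cG_\kappa$ and a map $X\times\bS\to P$ over $X$, such that
\begin{equation}\label{eq:up}
  \Map_X(P,A)\longrightarrow\Map_X(X\times\bS,A)
\end{equation}
is an equivalence for every $A\to X$ in $\cG_\kappa$. Choose $\beta<\kappa$ such that $P\to X$ is $\beta$-supported.

Let $\bS'=\iota_{\beta+1}r_{\beta+1}\bS$. Its coordinates are $\Delta S^n$ for $\alpha\leq\beta$ and $FS^n$ for $\alpha>\beta$, so $\bS'\to1$ lies in $\cG_\kappa$. The map $X\times\bS\to X\times\bS'$ is inverted by $r_{\beta+1}$. By Lemma \ref{lem:cart}(i), $X\times\bS'$ has the universal property \eqref{eq:up} for every $(\beta+1)$-supported $A\to X$.

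Both $P$ and $X\times\bS'$ are $(\beta+1)$-supported over $X$, and both lie in $\cG_\kappa$. Each of the two universal properties therefore applies to both objects, and so $P\simeq X\times\bS'$ over $X$. Hence $X\times\bS'\to X$ is $\beta$-supported. Since $X\to1$ is a surjection, $\bS'\to1$ is $\beta$-supported as well. Then its coordinate $\bS'_\beta=\Delta S^n$ is hypercomplete, contrary to the choice of $\cB$.
\end{proof}

\begin{corollary}\label{cor:pare}
There is a locally cartesian closed $\infty$-category with finite coproducts, natural numbers and the subobject classifier $1+1$, in which every map is classified by a univalent universe closed under dependent sums and products, and in which the span $1\leftarrow S^1\to1$ has no pushout.
\end{corollary}
\begin{proof}
Take the union of the tower. It contains $\Delta S^1$, which is $\kappa_0$-small and truncated. A pushout $P$ in the union would lie in some $\cG_{\kappa_i}$ and would satisfy \eqref{eq:up} with $X=1$ and $n=2$. We have just shown that this is impossible.
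\end{proof}

By Lemma \ref{lem:glthick}, a truncated map lies in $\cG_\kappa$ as soon as its base is $\kappa$-small. So the universes of this model contain the circle and are closed, up to equivalence, under $m$-truncations and $m$-truncated pushouts for every $m$. They are also closed under $W$-types, by Proposition \ref{prop:tower}. Thus every truncation of the $2$-sphere exists in the model, although the $2$-sphere does not.

\section{Families in a stable category}\label{sec:stable}

For an $\infty$-category $\cC$, let $\Fam(\cC)$ be the $\infty$-category of pairs $(K,E)$ with $K$ a space and $E:K\to\cC$ a functor. A map $p:(K,E)\to(K',E')$ consists of $|p|:K\to K'$ and a map $E\to|p|^*E'$. A finite limit is formed by taking the limit of the bases and then the limit of the pulled-back families. A colimit is formed by taking the colimit of the bases and then the colimit of the left Kan extensions.

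\begin{theorem}[Biedermann, Joyal; see \cite{Hoyois}]
If $\cC$ is presentable and stable, then $\Fam(\cC)$ is an $\infty$-topos.
\end{theorem}

For such $\cC$, the terminal object is $(\ast,0)$, and the base of $X$ is $|X|=\Map(1,X)$. We write $X_x\in\cC$ for the value of the family at a point $x$. For a map $p$ as above, let $T_p:K\to\cC$ be the fibre of $E\to|p|^*E'$. The pullback of $p$ along a point $x$ is the fibre of $|p|$ over $x$, equipped with the restriction of $T_p$. Composable maps give a fibre sequence
\begin{equation}\label{eq:fib}
  T_q\longrightarrow T_{pq}\longrightarrow|q|^*T_p .
\end{equation}
In particular, the diagonal $\delta$ of $p$ has $T_\delta\simeq\Omega T_p$.

\begin{lemma}\label{lem:famthick}
The base functor $\Fam(\cC)\to\cS$ is a thickening.
\end{lemma}
\begin{proof}
Its right adjoint is $K\mapsto(K,0)$, so $p$ is cartesian just when $T_p=0$. If $p$ is $n$-truncated, then its $(n+2)$-fold diagonal is an equivalence. So $\Omega^{n+2}T_p=0$, and $T_p=0$ by stability.
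\end{proof}

The next calculation uses biproducts in the same way as the construction of $\Pi$-types in the Diller-Nahm model of \cite{MvG}.

\begin{lemma}\label{lem:fampi}
Let $q:Z\to Y$, and let $P$ be its dependent product along $Y\to1$. Then $|P|$ is the space of sections of $q$, and at a section $s$ we have $P_s\simeq\lim_{|Y|}|s|^*T_q$.
\end{lemma}
\begin{proof}
The first claim holds because $|P|=\Map(1,P)$. Write $Y=(K,E)$ and let $V\in\cC$. The space $\Map_\cC(V,P_s)$ is that of maps $(\ast,V)\to P$ extending $s$. These are the maps $(K,V\oplus E)\to Z$ over $Y$ which restrict to $s$ on $(K,E)$. Since the product $V\oplus E$ is also a coproduct, such a map amounts to a map from the constant family $V$ to $|s|^*T_q$.
\end{proof}

\section{The stable Diller-Nahm model}\label{sec:dill}

Let $k=\mathbb F_2$. For inaccessible $\kappa$, let $\mathsf D_\kappa$ be the derived $\infty$-category of chain complexes over $k$ whose homology has cardinality less than $\kappa$. It is stable, is closed under $\kappa$-small limits and colimits of complexes, and has $\kappa$-small mapping spaces.

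Our types will come from $\Fam(\mathsf D_\kappa^{\mathrm{op}})$. A map $(U,X)\to(V,Y)$ there consists of $f:U\to V$ and chain maps $Y_{f(u)}\to X_u$. When the bases are sets and the complexes are free vector spaces in degree $0$, this is exactly \eqref{eq:dn}, with multiplicities counted modulo $2$.

Choose inaccessibles $\kappa_0<\kappa_1<\cdots<\mu$, and put $\cC=\operatorname{Ind}_\mu(\mathsf D_\mu^{\mathrm{op}})$. This is presentable and stable \cite[5.5.1.1]{HTT}, \cite[1.1.3.6]{HA}. The Yoneda embedding $\mathsf D_\mu^{\mathrm{op}}\to\cC$ preserves $\mu$-small limits and colimits \cite[5.1.3.2, 5.3.5.14]{HTT}. Hence the essential image $\cC_i$ of $\mathsf D_{\kappa_i}^{\mathrm{op}}$ is a stable subcategory of $\cC$, closed under $\kappa_i$-small limits and colimits.

\begin{definition}
An object $(K,E)$ of $\Fam(\cC)$ has \emph{level $i$} if $K$ is $\kappa_i$-small and $E$ takes values in $\cC_i$. The class $\cD_i$ consists of the maps $Y\to X$ whose pullback along every point $1\to X$ has level $i$.
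\end{definition}

Equivalently, $p\in\cD_i$ when $|p|$ is $\kappa_i$-small and $T_p$ takes values in $\cC_i$.

\begin{theorem}\label{thm:dill}
The classes $\cD_i$ form a tower. The resulting \emph{stable Diller-Nahm model} satisfies $\UFc$ and the pushout axioms.
\end{theorem}
\begin{proof}
A point of a coproduct lies in one summand, and points lift along surjections, so $\cD_i$ is local. A map in $\cD_i$ over $(K,E)$ is determined by $|p|$, $T_p$ and a connecting map $|p|^*E\to\Sigma T_p$. These data form an essentially small space, so $\cD_i$ has a classifier $U_i$.

Monomorphisms and $\Delta\mathbb N\to1$ have $T_p=0$, so they lie in $\cD_i$. Closure under composition and diagonals follows from \eqref{eq:fib}. Dependent products commute with base change, so it is enough to treat the product $P$ of a map $Z\to Y$ between objects of level $i$. Mapping spaces between such objects are $\kappa_i$-small, because those of $\cC_i$ are. By Lemma \ref{lem:fampi}, $|P|$ is $\kappa_i$-small and each $P_s$ is a $\kappa_i$-small limit of objects of $\cC_i$. Thus $P$ has level $i$, and $\cD_i$ is a display class.

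The base of $U_i$ is the space of objects of level $i$, which is $\kappa_{i+1}$-small. At a point $Y$, the loop object of $U_i$ is the object of self-equivalences of $Y$. This is a subobject of $Y^Y$, so it has level $i$. Its value at the identity is $\Omega((U_i)_Y)$. Hence $\Omega((U_i)_Y)\in\cC_i$, and $(U_i)_Y\in\cC_i$ by stability. So $U_i$ has level $i+1$, and we have a tower. It gives a model of $\UFc$ by Lemmas \ref{lem:thick} and \ref{lem:famthick}.

A pushout of objects of level $i$ has a $\kappa_i$-small base, and its values are $\kappa_i$-small colimits of objects of $\cC_i$. So it has level $i$. Pushouts in an $\infty$-topos commute with base change. Therefore the pushout of the generic span in $\cU_i$ lies in $\cD_i$, and its universal property holds in every context.
\end{proof}

In particular, the union of this tower is an elementary $\infty$-topos. We now use the reversal of arrows in \eqref{eq:dn}, which makes $\Phi_A$ grow like a double dual.

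\begin{theorem}\label{thm:hit}
In the stable Diller-Nahm model there is a pointed type $A:\cU_0$ such that, for every $i$, the type
\[
  \textstyle\sum_{H:\cU_i}\ (H\simeq\Phi_A(H))
\]
is empty. Hence $\UFc$ with the pushout axioms does not prove that the higher inductive types \eqref{eq:hit} exist in any universe.
\end{theorem}
\begin{proof}
Let $A=(\ast,k)$, with its unique point. If the displayed type is not initial, then it has a point. So there is an object $H$ of level $i$ with $H\simeq\Phi_A(H)$. Write $H^A=(K,E)$, where $K=\Map(A,H)$ is $\kappa_i$-small. Then $\Phi_A(H)$ is the pushout of
\[
  (\ast,0)\longleftarrow(K,E)\longrightarrow(K,E\oplus k).
\]
Its base is a point. Its value there is the cofibre of $\colim_KE\to\colim_K(E\oplus k)$, which is $\colim_Kk$. This colimit is computed in $\mathsf D_{\kappa_i}^{\mathrm{op}}$, so it is the cochain complex $C^*(K;k)$. Therefore
\[
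  K\simeq\Map(A,\Phi_A(H))\simeq\Map_{\mathsf D_{\kappa_i}}(C^*(K;k),k).
\]
Since $k$ is a field, taking components gives
\[
  \pi_0K\cong\operatorname{Hom}_k(H^0(K;k),k)=\operatorname{Hom}_k(k^{\pi_0K},k).
\]
The dual of a vector space is at least as large as the space itself. So $2^{\pi_0K}$ injects into $\pi_0K$, contradicting Cantor's theorem. The last statement follows from Lemma \ref{lem:lambek}.
\end{proof}

\section{Conclusion}

We have separated three levels of univalent type theory: the theory without higher inductive types, its extension by pushouts, and its extension by general recursive higher inductive types. Both separations hold in the presence of excluded middle and choice. The first already occurs at the $2$-sphere, so the construction of the circle in \cite{BBGS} extends to no higher dimension. The second shows that a Dialectica construction can be compatible with univalence.

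Two questions remain. Both models violate Whitehead's principle, and we do not know whether that principle alone makes pushouts constructible in $\UF$. We also do not know whether localizations at arbitrary maps, in the sense of \cite{RSS}, can be constructed from pushouts in $\UFc$.

\end{document}
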